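\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\def\R{\mathbb{R}}
\def\RCD{\mathrm{RCD}}
\def\sfd{\mathsf{d}}
\def\m{\mathfrak{m}}
\def\HN{\mathcal{H}^N}
\def\F{\mathcal{F}}
\def\Lip{\mathrm{Lip}}
\def\Hess{\operatorname{Hess}}
\def\loc{\mathrm{loc}}

\title{Monotonicity on cones and boundedness of stable solutions in RCD spaces and non-smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a monotonicity formula, with an associated decay estimate, for stable solutions of $-\Delta u=f(u)$ on metric measure cones, where $f$ is non-negative, non-decreasing and convex.\\
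As applications we obtain, in the optimal range of dimensions $N\le 9$, a universal H\"older estimate and a Liouville theorem on non-collapsed $\RCD(K,N)$ spaces, and a positive answer to Brezis' question on the boundedness of extremal solutions in all $C^1$ domains and all Lipschitz polyhedra, convex or not.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper shows that stable solutions of semilinear elliptic equations are bounded up to dimension nine in two non-smooth situations: on non-collapsed $\RCD$ spaces, and up to the boundary in a class of Lipschitz domains of $\R^N$. Both results come from a monotonicity formula on cones. We first recall the problem and then state the results.
\medskip

Let $\F$ be the class of non-decreasing convex functions $f:\R\to[0,\infty)$, and write $f'$ for the left derivative. Let $\Omega\subset\R^N$ be a bounded domain and let $f\in\F$ satisfy $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. There is $\lambda^*\in(0,\infty)$ such that the problem
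\begin{equation}\label{eq:gelfand}
-\Delta u=\lambda f(u)\quad\text{in }\Omega,\qquad u\in W^{1,2}_0(\Omega),
\end{equation}
has a minimal bounded solution $u_\lambda$ for $0<\lambda<\lambda^*$, and no bounded solution for $\lambda>\lambda^*$. The increasing limit $u^*$ of $u_\lambda$ as $\lambda\uparrow\lambda^*$ is the \emph{extremal solution}. It can be unbounded when $N\ge10$ \cite{JL}, and Brezis \cite{Brezis} asked whether it is always bounded when $N\le9$; see also \cite{BV}.

The answer was shown to be positive for exponential and power nonlinearities in \cite{CR}, for $N\le3$ in \cite{Nedev}, for $N=4$ in \cite{Cabre,Villegas}, and for balls in \cite{CC}. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} solved the problem for all $N\le9$ in domains that are $C^3$, or convex and $C^1$. Erneta extended their estimates to operators with Lipschitz coefficients \cite{Erneta1} and to $C^{1,1}$ domains \cite{Erneta2}. Geodesic balls in rotationally symmetric manifolds were treated in \cite{CS}.

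To the best of our knowledge, the question has remained open for less regular domains, such as $C^1$ domains and non-convex polyhedra, and no estimate in the optimal range was known under a lower Ricci curvature bound. The obstacle is the same in the two cases. The proof in \cite{CFRS} differentiates the equation along the dilation field $x\cdot\nabla$, and this field has no sufficiently regular substitute.

Fiorani, Mondino and Semola \cite{FMS} met a similar obstacle for perimeter minimizers in $\RCD$ spaces. They proved a monotonicity formula only at the tip of an exact cone, by a comparison argument instead of a first variation, and then reached the ambient space by blow-up. We take this strategy from their work. Related arguments for one-phase free boundary problems appear in \cite{CZZ,Wang}.

\subsection{Monotonicity Formula}

We use the following notion of solution.

\begin{definition}[Stable Solution]
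Let $\Omega$ be an open subset of an $\RCD(K,N)$ space $(X,\sfd,\m)$ and let $f\in\F$. A function $u\in W^{1,2}_\loc(\Omega)$ is a \emph{stable solution} in $\Omega$, with nonlinearity $f$, if $f(u)\in L^1_\loc(\Omega)$ and
\[
\int\nabla u\cdot\nabla\varphi=\int f(u)\varphi,\qquad \int f'(u)\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in\Lip_c(\Omega).
\]
\end{definition}

The scale invariant energy of $u$ is
\[
\Phi_u(x,\rho):=\rho^2\fint_{B_\rho(x)}|\nabla u|^2.
\]
A \emph{model cone} is a pair $(X,D)$ of one of the following two kinds:
\begin{itemize}
\item[(a)] $X=D=C(Z)$ is the metric measure cone over an $\RCD(N-2,N-1)$ space $Z$;
\item[(b)] $X=\R^N$ and $D$ is an open cone with tip $0$ and $|B_1\setminus D|\ge\kappa|B_1|$, for some $\kappa>0$.
\end{itemize}
We write $O$ for the tip, $r=\sfd(O,\cdot)$, $B_\rho=B_\rho(O)$ and $\Phi(\rho)=\Phi_u(O,\rho)$. In case (b) solutions are always assumed to be non-negative and to vanish on $\partial D$. This means that $\chi u\in W^{1,2}_0(D)$ for every Lipschitz $\chi$ compactly supported in the ball under consideration, and $u$ is extended by zero outside $D$.

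\begin{theorem}[Monotonicity Formula]\label{thm:mono}
Let $N\ge3$, let $(X,D)$ be a model cone and let $u\in W^{1,2}(B_2)$ be a stable solution in $D\cap B_2$ with a Lipschitz nonlinearity $f\in\F$. If $N\le9$, then
\begin{equation}\label{eq:mono}
\Phi(\rho)+\frac1{\m(B_1)}\int_{B_1\setminus B_\rho}\frac{(\partial_ru)^2}{r^{N-2}}\le C(N)\,\Phi(2)\qquad\text{for }0<\rho\le1.
\end{equation}
Moreover, there is an exponent $\beta_0$, with $\beta_0=\beta_0(N,\kappa)>0$ if $N\le9$ and $\beta_0=4-N+2\sqrt{N-1}$ if $N\ge10$, such that
\begin{equation}\label{eq:decay}
\Phi(\rho)\le C(N,\kappa,\beta)\,\rho^\beta\,\Phi(2)\qquad\text{for }0<\rho\le1\text{ and }\beta<\beta_0.
\end{equation}
In case (a) the constants do not involve $\kappa$.
\end{theorem}

Thus $\Phi$ is monotone up to a dimensional factor, and no constant depends on $f$. For $\R^N$ and for the half-space these estimates are due to \cite{CFRS}, and the test function $r\partial_ru$ goes back to \cite{CC}. We compare $u$ with its own dilates, which requires no regularity of $Z$ or of $\partial D$. In \cite{CFRS} the passage from \eqref{eq:mono} to \eqref{eq:decay} relies on gradient estimates up to a smooth boundary. We replace it with a direct inequality valid on every model cone.

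\subsection{Regularity of stable solutions and other applications}

The first application is an interior estimate.

\begin{theorem}\label{thm:RCD}
Let $N\ge3$ and let $(X,\sfd,\HN)$ be an $\RCD(-(N-1),N)$ space with $\HN(B_1(p))\ge v>0$. Let $u$ be a stable solution in $B_2(p)$ with nonlinearity $f\in\F$. If $N\le9$, then $u$ is locally Lipschitz and
\[
\|u\|_{C^\alpha(B_1(p))}\le C(N,v)\,\|u\|_{L^1(B_2(p))},\qquad\text{with }\alpha=\alpha(N)>0.
\]
If $N\ge10$, then for all $x\in B_1(p)$, $0<\rho\le1/8$ and $a<2+2\sqrt{N-1}$,
\[
\int_{B_\rho(x)}|\nabla u|^2\le C(N,v,a)\,\rho^a\,\|u\|^2_{L^1(B_2(p))}.
\]
\end{theorem}

The theorem applies to Alexandrov spaces, to non-collapsed Ricci limit spaces, and to arbitrary convex bodies with the Neumann condition. The dependence of the constants on $N$ and $v$ alone seems new also for smooth manifolds. The case $N\le2$ follows by multiplying $X$ by a Euclidean factor.

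The thresholds are optimal. The function $-2\log|x|$ is a stable solution in $\R^{10}$. For $N\ge11$, so is $|x|^{-k}$ in $\R^N$ with $k=N/2-2-\sqrt{N-1}$, and its energy in $B_\rho$ is a multiple of $\rho^{2+2\sqrt{N-1}}$. On the other hand, the interior estimate of \cite{CFRS} in $\R^N$ only requires $f\ge0$, whereas we also use monotonicity and convexity, as in Brezis' question.
\medskip

The second application concerns the Dirichlet problem in $\R^N$.

\begin{definition}[Asymptotically Conical Domain]
Let $\Omega\subset\R^N$ be a bounded Lipschitz domain. A scale $\rho>0$ is \emph{$\delta$-conical} at $x\in\partial\Omega$ if there is a dilation invariant set $D$ such that $|(\rho^{-1}(\Omega-x)\,\triangle\,D)\cap B_1|\le\delta$. We call $\Omega$ \emph{asymptotically conical} if, for every $\delta>0$,
\[
\lim_{k\to\infty}\ \sup_{x\in\partial\Omega}\ \frac1k\,\#\{1\le j\le k:\ 2^{-j}\text{ is not $\delta$-conical at }x\}=0.
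\]
\end{definition}

This class contains the $C^1$ domains, the Lipschitz polyhedra, the Lipschitz domains that are locally convex or locally concave, and their images under $C^1$ diffeomorphisms; see Lemma \ref{lem:examples}.

\begin{theorem}\label{thm:bdry}
Let $3\le N\le9$ and let $\Omega\subset\R^N$ be asymptotically conical. There are $\alpha,C>0$, depending only on $\Omega$, such that every stable solution $u\in W^{1,2}_0(\Omega)$, with any nonlinearity $f\in\F$, satisfies
\[
\|u\|_{C^\alpha(\overline\Omega)}\le C\,\|u\|_{L^1(\Omega)}.
\]
\end{theorem}

\begin{corollary}[Brezis' question]\label{cor:brezis}
Let $3\le N\le9$ and let $f\in\F$ satisfy $f(0)>0$ and $f(t)/t\to\infty$.
\begin{itemize}
\item[i)] If $\Omega\subset\R^N$ is asymptotically conical, the extremal solution of \eqref{eq:gelfand} is bounded, and H\"older continuous in $\overline\Omega$.
\item[ii)] If $\Omega$ is a bounded connected open subset of an $\RCD(K,N)$ space $(X,\sfd,\HN)$ with $\overline\Omega\ne X$, the extremal solution is locally Lipschitz in $\Omega$.
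\end{itemize}
\end{corollary}

The last application is a Liouville theorem. For $\R^N$ see \cite{DF}.

\begin{theorem}\label{thm:liouville}
Let $3\le N\le9$ and let $(X,\sfd,\HN)$ be an $\RCD(0,N)$ space with Euclidean volume growth. Let $u$ be a stable solution in $X$ with nonlinearity $f\in\F$. If $u\ge-C(1+\sfd(p,\cdot))^\gamma$ for some $p\in X$ and $0\le\gamma<\alpha(N)$, then $u$ is constant.
\end{theorem}

Our arguments need conical blow-ups, so they leave the following unanswered.
\smallskip

\textbf{Open question:} does the H\"older estimate of Theorem \ref{thm:RCD} hold on collapsed $\RCD(K,N)$ spaces with $N<10$? Does Theorem \ref{thm:bdry} hold in every Lipschitz domain?

\section{Preliminaries}

Throughout, $N\ge3$ and integrals are taken with respect to the reference measure. The space $W^{1,2}_0(U)$ is the closure of $\Lip_c(U)$, and its elements are extended by zero.

\subsection{RCD spaces and cones}

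We use the following facts about an $\RCD(-(N-1),N)$ space $(X,\sfd,\m)$.

\begin{itemize}
\item[(R1)] On balls of bounded radius, the doubling property, the Poincar\'e inequality and the Sobolev inequality with exponent $2N/(N-2)$ hold with constants depending only on $N$ \cite{Sturm,Rajala,BB}. Consequently \cite{BB}, non-negative subharmonic functions in $B_{2\rho}$ satisfy $\sup_{B_\rho}w\le C\fint_{B_{2\rho}}w$, and non-negative superharmonic ones satisfy the weak Harnack inequality $\fint_{B_\rho}w\le C\inf_{B_\rho}w$. In particular the strong minimum principle holds.

\item[(R2)] If $\Delta u\in L^\infty_\loc$, then $u$ is locally Lipschitz \cite{Jiang}. Suppose also that $\Delta u\in W^{1,2}_\loc$. Set $g=|\nabla u|$, and $\nu=\nabla u/g$ on $\{g>0\}$. Then $g\in W^{1,2}_\loc$, $\nabla g=\Hess u(\nu)$ on $\{g>0\}$, and \cite{Gigli}
\begin{equation}\label{eq:bochner}
-\int g\,\nabla g\cdot\nabla\varphi\ge\int\varphi\,\big(|\Hess u|^2+\nabla u\cdot\nabla\Delta u-(N-1)g^2\big)
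\end{equation}
for all $0\le\varphi\in\Lip_c$. If $\m=\HN$, the tangent module has dimension $N$ and $\Delta u=\operatorname{tr}\Hess u$ \cite{Han,DPG2}.

\item[(R3)] Let $\m=\HN$ and let $\theta(x,\rho)$ be the ratio between $\HN(B_\rho(x))$ and the volume of a ball of radius $\rho$ in hyperbolic $N$-space. Then $\theta\le1$, and $\theta$ is non-increasing in $\rho$. Pointed spaces with $\HN(B_1(x))\ge v$ form a compact class for the pointed measured Gromov--Hausdorff topology, and $\HN$ passes to the limit \cite{DPG2}. An $\RCD(0,N)$ space in which $\HN(B_\rho(x))/\rho^N$ is constant is a model cone of kind (a) with tip $x$ \cite{DPG1,Ketterer}.

\item[(R4)] Let $(X_i,x_i)\to(X,x)$ as in (R3). A bounded sequence $u_i\in W^{1,2}(B_R(x_i))$ has a subsequence converging to some $u$, strongly in $L^2$ and weakly in $W^{1,2}$, on smaller balls, and the energy is lower semicontinuous. Every $\varphi\in\Lip_c(B_R(x))$ is a strong $W^{1,2}$ limit of functions $\varphi_i\in\Lip_c(B_R(x_i))$, which can be taken non-negative if $\varphi$ is. Moreover $\int\nabla u_i\cdot\nabla\varphi_i\to\int\nabla u\cdot\nabla\varphi$. See \cite{AH1,AH2}.
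\end{itemize}

The cone $C(Z)$ carries the measure $r^{N-1}dr\otimes\m_Z$ and is an $\RCD(0,N)$ space \cite{Ketterer}. Sobolev functions on it are absolutely continuous along almost every ray. They satisfy $|\partial_ru|\le|\nabla u|$ and $\nabla u\cdot\nabla\eta(r)=\eta'(r)\partial_ru$ \cite{GH}. The dilation $(r,z)\mapsto(tr,z)$ multiplies distances by $t$ and the measure by $t^N$.

\subsection{Stable solutions}

The class of stable solutions is invariant under rescalings of the distance and under $u\mapsto au+b$ with $a>0$, with a corresponding change of $f\in\F$. Stable solutions are superharmonic. If $u\in W^{1,2}(U)$ is a stable solution in $U$, then by Fatou's lemma and density the equation and the stability inequality hold for all $\varphi\in W^{1,2}_0(U)$. Hence the bilinear form
\[
Q(\varphi,\xi):=\int\nabla\varphi\cdot\nabla\xi-f'(u)\varphi\xi,\qquad Q(\varphi):=Q(\varphi,\varphi),
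\]
is non-negative on $W^{1,2}_0(U)$ and satisfies the Cauchy--Schwarz inequality.

For $L>0$ let $M_L:=\sup\{t:f'(t)\le L\}\in(-\infty,\infty]$. Let $f_L\in\F$ be equal to $f$ on $(-\infty,M_L]$ and affine with slope $L$ afterwards. Then
\begin{equation}\label{eq:fL}
f_L'=\min\{f',L\},\qquad 0\le f(t)-f_L(t)\le f'(t)(t-M_L)_+.
\end{equation}
Approximation by solutions with Lipschitz nonlinearities is also used in \cite{CFRS}. We need a quantitative version.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $U\subset U'$ be bounded open sets with $\overline U\ne X$, and let $u\in W^{1,2}(U')$ be a stable solution in $U'$. Suppose that $\zeta\in W^{1,2}_0(U')$ equals $(u-M_L)_+$ on $U$. Then there is $w\in W^{1,2}_0(U)$ with the following properties:
\begin{itemize}
\item[i)] $u-w$ is a stable solution in $U$ with nonlinearity $f_L$, and it is non-negative if $u$ is;
\item[ii)] $w\ge0$ and $\|\nabla w\|_{L^2}\le\|\nabla u\|_{L^2(U)}$;
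\item[iii)] $\int\nabla w\cdot\nabla\varphi\ge-\|\nabla\zeta\|_{L^2}\|\nabla\varphi\|_{L^2}$ for all $0\le\varphi\in\Lip_c(U')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h$ be the harmonic replacement of $u$ in $U$. Starting from $v_0=u$, solve $-\Delta v_{k+1}=f_L(v_k)$ with $v_{k+1}-u\in W^{1,2}_0(U)$. By the maximum principle, $h\le v_{k+1}\le v_k\le u$. The limit $v$ solves $-\Delta v=f_L(v)$, and it is stable because $f_L'(v)\le f'(u)$. Set $w=u-v$. This gives i). Moreover,
\[
\int|\nabla w|^2=\int(f(u)-f_L(v))w\le\int f(u)(u-h)=\int|\nabla(u-h)|^2\le\int_U|\nabla u|^2,
\]
which is ii).

By convexity and \eqref{eq:fL} we have $f(u)-f_L(v)\le f'(u)w+f'(u)(v-M_L)_+$. We also have $(v-M_L)_+w\le(u-M_L)_+^2$. Therefore
\[
Q(w)\le\int_Uf'(u)(u-M_L)_+^2\le\int f'(u)\zeta^2\le\int|\nabla\zeta|^2.
\]
For $\varphi\ge0$ we conclude that $\int\nabla w\cdot\nabla\varphi\ge Q(w,\varphi)\ge-Q(w)^{1/2}Q(\varphi)^{1/2}$, and iii) follows.
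\end{proof}

The next lemma adapts the higher integrability argument of \cite{CFRS}, which is based on the inequality of Sternberg and Zumbrun \cite{SZ}.

\begin{lemma}[Higher integrability]\label{lem:higher}
There are $s>2$ and $C$, depending only on $N$, with the following property. Let $(X,\sfd,\HN)$ be an $\RCD(-(N-1),N)$ space and let $u$ be a stable solution in $B_{2\rho}(x)\neq X$, with $\rho\le1$. Then
\[
\Big(\fint_{B_\rho(x)}|\nabla u|^s\Big)^{1/s}\le\frac C\rho\fint_{B_{2\rho}(x)}|u-c|\qquad\text{for every }c\in\R.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We first prove, for Lipschitz $f$, that
\begin{equation}\label{eq:RH}
\Big(\fint_{B_\rho}|\nabla u|^s\Big)^{1/s}\le C\Big(\fint_{B_{2\rho}}|\nabla u|^2\Big)^{1/2}.
\end{equation}
Normalize so that $\rho=1$, $\m(B_2)=1$, $\int_{B_2}u=0$ and $\int_{B_2}|\nabla u|^2=1$. By Moser iteration $u$ is locally bounded, so (R2) applies. Set $A=\Delta u-\Hess u(\nu,\nu)$ on $\{g>0\}$ and $A=0$ elsewhere. Since $A$ is the trace of the Hessian on $\nu^\perp$, we have $A^2\le(N-1)(|\Hess u|^2-|\nabla g|^2)$. We add \eqref{eq:bochner} with $\varphi=\eta^2$ to the stability inequality with $\varphi=g\eta$. The terms containing $f'(u)$ and $\nabla g\cdot\nabla\eta$ cancel, and
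\[
\frac1{N-1}\int A^2\eta^2\le\int g^2\big(|\nabla\eta|^2+(N-1)\eta^2\big).
\]
Hence $\int_{B_{3/2}}A^2\le C$.

Now let $\eta$ be a cut-off between $B_1$ and $B_{3/2}$, and let $\psi:\R\to[0,1]$ be Lipschitz and non-increasing. We test the equation with $g\psi(u)\eta$ and use $\nabla g\cdot\nabla u=-g(f(u)+A)$. This gives
\[
\int g^3|\psi'(u)|\eta=-\int(2f(u)+A)\,g\psi(u)\eta+\int g\psi(u)\nabla u\cdot\nabla\eta\le C,
\]
because $f\ge0$. Choosing $|\psi'(t)|=\frac\sigma2(1+|t|)^{-1-\sigma}$ we get $\int_{B_1}g^3(1+|u|)^{-1-\sigma}\le C/\sigma$. Fix $\sigma>0$ and $s\in(2,3)$ with $(1+\sigma)s/(3-s)\le2N/(N-2)$. The H\"older and Sobolev inequalities yield $\int_{B_1}g^s\le C$.
\smallskip

\textbf{Step 2.} Let $f\in\F$ be arbitrary and let $B_{4t}(y)\subset B_{2\rho}(x)$, with $t\le\rho$. We apply Lemma \ref{lem:trunc} with $U=B_{2t}(y)$, $U'=B_{3t}(y)$ and $\zeta_L=\chi(u-M_L)_+$, for a cut-off $\chi$. As $L\to\infty$ we have $M_L\to\infty$, so $\zeta_L\to0$ in $W^{1,2}$. Any weak limit of the functions $w_L$ is therefore non-negative and superharmonic in $U'$. It vanishes outside $U$, hence it is zero. By Step 1 applied to $u-w_L$ and lower semicontinuity, \eqref{eq:RH} holds for $u$ on $B_t(y)$.

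By covering, interpolation between $L^1$ and $L^s$, and the iteration lemma \cite[Lemma 6.1]{Giusti}, we deduce that $(\fint_{B_\rho}|\nabla u|^s)^{1/s}\le C\fint_{B_{3\rho/2}}|\nabla u|$.
\smallskip

\textbf{Step 3.} We may take $c=0$ and $u\not\equiv0$. By (R1) applied to $u_-$, there is $a=C\fint_{B_{2\rho}}|u|$ such that $V:=u+a\ge a/2$ on $B_{7\rho/4}$. Let $b=1/(N-1)$. Testing with $V^{-b}\eta^2$ gives $\fint_{B_{3\rho/2}}|\nabla V|^2V^{-1-b}\le C\rho^{-2}a^{1-b}$. The Sobolev inequality for $V^{(1-b)/2}$ then gives $\fint_{B_{3\rho/2}}V^{1+b}\le Ca^{1+b}$. By Cauchy--Schwarz, $\fint_{B_{3\rho/2}}|\nabla u|\le Ca/\rho$.
\end{proof}

\section{Monotonicity Formula}

This section is devoted to the estimates at the tip of a model cone. We normalize $\m(B_1)=1$, so that $\Phi(\rho)=\rho^{2-N}\int_{B_\rho}|\nabla u|^2$. All integrals are taken over $D$.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
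The plan is as follows. In Step 1 we compare $u$ with its dilates and obtain two identities. In Step 2 we combine them with power weights, which proves \eqref{eq:mono} and settles the case $N\ge10$. Step 3 is a rigidity estimate: if the radial derivative is small on a wide annulus, then the energy is small inside. In Step 4 we deduce the decay.
\medskip

\textbf{Step 1. Comparison with dilates.}\\
For $t<1$ let $u^t(r,z)=u(tr,z)$. It solves $-\Delta u^t=t^2f(u^t)$, and in case (b) it vanishes on $\partial D$. As $t\uparrow1$,
\[
\omega_t:=\frac{u^t-u}{1-t}\longrightarrow\omega:=-r\partial_ru,\qquad \frac{f(u^t)-f(u)}{1-t}\longrightarrow f'(u)\omega\qquad\text{in }L^2_\loc(B_2),
\]
because $u$ and $f(u)$ are Sobolev functions. Hence $\Delta\omega_t$ is bounded in $L^2_\loc$. By the Caccioppoli inequality, $\omega_t$ is bounded in $W^{1,2}_\loc(B_2)$. It follows that $\omega\in W^{1,2}_\loc(B_2)$, that $\omega$ vanishes on $\partial D$ in case (b), and that
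\[
-\Delta\omega=f'(u)\omega-2f(u).
\]
Let $\psi:=\omega_+$ and let $\eta=\eta(r)$ be Lipschitz with compact support in $[0,2)$. Testing with $\psi\eta^2$ gives the first identity,
\begin{equation}\label{eq:id1}
Q(\psi\eta)+2\int f(u)\psi\eta^2=\int\psi^2\eta'^2.
\end{equation}
Both terms on the left are non-negative.

Next we test the equation for $u$ with $2\omega_t\eta^2$:
\[
2\int f(u)\omega_t\eta^2=\int\frac{|\nabla u^t|^2-|\nabla u|^2}{1-t}\,\eta^2-(1-t)\int|\nabla\omega_t|^2\eta^2+4\int\omega_t\eta\eta'\partial_ru.
\]
We have $\int|\nabla u^t|^2\eta^2=t^{2-N}\int|\nabla u|^2\eta^2(r/t)$. Letting $t\uparrow1$ gives the second identity,
\begin{equation}\label{eq:id2}
2\int f(u)\omega\eta^2=\int\big((N-2)\eta^2+2r\eta\eta'\big)|\nabla u|^2-4\int r\eta\eta'(\partial_ru)^2.
\end{equation}

\textbf{Step 2. Monotonicity.}\\
Since $f\ge0$ and $\omega\le\psi\le r|\partial_ru|$, identities \eqref{eq:id1} and \eqref{eq:id2} imply
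\[
\int\big((N-2)\eta^2+2r\eta\eta'\big)|\nabla u|^2\le\int\big(r^2\eta'^2+4r\eta\eta'\big)(\partial_ru)^2.
\]
Given $a>0$, take $\eta=\max\{r,\rho\}^{-a/2}$ on $[0,1]$ and $\eta=(3-2r)_+$ for $r\ge1$. Then
\[
\frac{N-2}{\rho^a}\int_{B_\rho}|\nabla u|^2+\int_{B_1\setminus B_\rho}r^{-a}\Big((N-2-a)|\nabla u|^2+\frac{a(8-a)}4(\partial_ru)^2\Big)\le C\Phi(2).
\]
If $N\le9$, the choice $a=N-2$ proves \eqref{eq:mono}. If $N\ge10$ and $a<2+2\sqrt{N-1}$, then $N-2-a>0$ and $N-2-a+a(8-a)/4>0$. So the second integrand is non-negative, and \eqref{eq:decay} follows with $\beta=a+2-N$. From now on $N\le9$.
\medskip

\textbf{Step 3. Rigidity.}\\
Suppose that $u$ is a stable solution in $D\cap B_4$ and let $0<\sigma\le1/2$. Set $E=\Phi(4)$ and $R=\int_{B_2\setminus B_\sigma}(\partial_ru)^2$, so that $R\le CE$. We claim that
\begin{equation}\label{eq:rigid}
\Phi(\sigma)\le C\sigma^2E+C\sigma^{1-N}\sqrt{RE},\qquad C=C(N,\kappa).
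\end{equation}
Let $V=u-\inf_{B_3}u$ in case (a) and $V=u$ in case (b). Then $V\ge0$ on $B_3$ and $\int_{B_3}V^2\le CE$. In case (a) this follows from the Poincar\'e inequality and from (R1) applied to $(\fint_{B_4}u-u)_+$. In case (b) it holds because $u$ vanishes on a fraction $\kappa$ of the ball.

Let $\eta$ be a radial cut-off between $B_1$ and $B_2$, and $\tilde\eta$ one between $B_2$ and $B_3$. Since $\tilde\eta=1$ wherever $\eta\neq0$, the equation gives
\[
Q(\psi\eta^2,V\tilde\eta)=\int\big(f(u)-f'(u)V\big)\psi\eta^2.
\]
By \eqref{eq:id1}, applied to $\eta$ and to $\eta^2$, both $\int f(u)\psi\eta^2$ and $Q(\psi\eta^2)$ are at most $CR$. Also $Q(V\tilde\eta)\le CE$. The Cauchy--Schwarz inequality for $Q$ yields
\begin{equation}\label{eq:CS}
\int_{B_1}\big(f'(u)V+f(u)\big)\psi\le C\sqrt{RE}.
\end{equation}

Consider $G:=f(u)V\ge0$. Testing the equation with $V\eta$ shows that $\int_{B_1}G\le CE$. Along almost every ray,
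\[
-r\partial_rG=(f'(u)V+f(u))\omega\le(f'(u)V+f(u))\psi.
\]
By scaling, $\frac{d}{dt}\big(t^{-N}\int_{B_t}G\big)=t^{-N-1}\int_{B_t}r\partial_rG$. Integrating over $2\sigma<t<1$ and using \eqref{eq:CS}, we obtain
\[
\int_{B_{2\sigma}}G\le C\sigma^NE+C\sqrt{RE}.
\]
Finally, let $\chi$ be a radial cut-off between $B_\sigma$ and $B_{2\sigma}$. Testing the equation with $V\chi$,
\[
\int_{B_\sigma}|\nabla u|^2\le\int G\chi-\int V\chi'\partial_ru\le C\sigma^NE+C\sigma^{-1}\sqrt{RE}.
\]
This is \eqref{eq:rigid}.
\medskip

\textbf{Step 4. Decay.}\\
Return to $u$ in $B_2$ and normalize $\Phi(2)=1$. Fix $\sigma\le1/2$ and $k\in\mathbb N$, and let $\rho_j=\frac12(\sigma/2)^j$ for $0\le j<k$. The annuli $B_{2\rho_j}\setminus B_{\sigma\rho_j}$ are disjoint subsets of $B_1$. By \eqref{eq:mono}, for some $j$ we have
\[
\rho_j^{2-N}\int_{B_{2\rho_j}\setminus B_{\sigma\rho_j}}(\partial_ru)^2\le\frac Ck,\qquad\Phi(4\rho_j)\le C.
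\]
We apply \eqref{eq:rigid} at scale $\rho_j$, and then \eqref{eq:mono} in the ball $B_{\sigma\rho_j}$. This gives
\[
\Phi(\rho)\le C\Phi(\sigma\rho_j)\le C\sigma^2+C\sigma^{1-N}k^{-1/2}\qquad\text{for all }\rho\le\rho_k.
\]
Choose first $\sigma$ and then $k$ so that the right-hand side is at most $1/2$. Thus $\Phi(\rho_k)\le\frac12\Phi(2)$, where $\rho_k$ depends only on $N$ and $\kappa$. Iterating this inequality proves \eqref{eq:decay} for some $\beta_0>0$.
\end{proof}

\section{Regularity of Stable Solutions and further applications}

We now carry the decay from exact cones to almost conical scales. As in the quantitative stratification of \cite{CN}, the remaining scales are too few to affect the outcome.

In an $\RCD(-(N-1),N)$ space $(X,\sfd,\HN)$, we call a scale $\rho$ \emph{$\delta$-pinched} at $x$ if
\[
\rho\le\delta^2\qquad\text{and}\qquad\theta(x,\delta\rho)-\theta(x,\rho/\delta)\le\delta.
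\]
For a Lipschitz domain $\Omega$, we let $\kappa>0$ be a lower bound for the density of the complement of the epigraphs that describe $\partial\Omega$.

\begin{proposition}[Decay at almost conical scales]\label{prop:main}
Let $\beta<\beta_0$. In each of the following settings there are $\tau=2^{-m}<1$ and $\delta>0$ such that
\begin{equation}\label{eq:step}
\Phi_u(x,\tau\rho)\le\tau^\beta\,\Phi_u(x,\rho).
\end{equation}
\begin{itemize}
\item[(I)] The space $(X,\sfd,\HN)$ is $\RCD(-(N-1),N)$ with $\HN(B_1(x))\ge v$, the scale $\rho$ is $\delta$-pinched at $x$, and $u$ is a stable solution in $B_\rho(x)$. Here $\tau$ and $\delta$ depend only on $N,v,\beta$.
\item[(B)] $N\le9$, $\Omega\subset\R^N$ is a bounded Lipschitz domain, the scale $\rho\le\delta$ is $\delta$-conical at $x\in\partial\Omega$, and $u\in W^{1,2}_0(\Omega)$ is a stable solution in $\Omega$. Here $\tau$ and $\delta$ depend only on $\Omega,\beta$.
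\end{itemize}
\end{proposition}

Case (B) uses Lemma \ref{lem:cacc} below. That lemma relies on Theorem \ref{thm:RCD}, whose proof needs only case (I).

\begin{proof}
We treat the two cases together and argue by contradiction. Step 1 produces a model cone. Steps 2 and 3 show that the limit of the solutions can be approximated by solutions to which Theorem \ref{thm:mono} applies. Step 4 concludes.

Fix $\beta<\beta'<\beta_0$. The number $\tau\le1/16$ will be chosen in Step 4, and the constants $C$ do not depend on it.
\medskip

\textbf{Step 1. Blow-up.}\\
Suppose that \eqref{eq:step} fails for a sequence with $\delta_i\to0$. We rescale so that $\rho_i=1$ and obtain stable solutions $u_i$, with nonlinearities $f_i$, such that
\[
\Phi_{u_i}(x_i,1)=1,\qquad\Phi_{u_i}(x_i,\tau)>\tau^\beta.
\]
All balls below are centered at $x_i$ or at the limit point. We pass to subsequences without relabelling.

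In case (I) we set $D_i=X_i$ and subtract from $u_i$ its average on $B_1$. By (R3) and the pinching, the spaces $X_i$ converge to a model cone $X=D$ of kind (a).

In case (B) we have $u_i\ge0$. After a rigid motion, the rescaled domains $D_i$ coincide in $B_2$ with epigraphs of uniformly Lipschitz functions, which converge uniformly. The characteristic function of the limit epigraph is, in $B_1$, an $L^1$ limit of dilation invariant functions. So the limit coincides in $B_1$ with a Lipschitz cone $D$, and $(\R^N,D)$ is a model cone of kind (b).

In both cases $u_i$ is bounded in $W^{1,2}(B_1)$. It converges to some $u$, strongly in $L^2$ and weakly in $W^{1,2}$, on smaller balls. By Lemma \ref{lem:higher} in case (I) and Lemma \ref{lem:cacc} in case (B), there is $s>2$ such that
\begin{equation}\label{eq:apriori}
\int_{B_{1/2}}|\nabla u_i|^s+|u_i|^s\le C,\qquad\Phi_{u_i}(x_i,\tau)\le C\fint_{B_{2\tau}}|u_i-c|^2.
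\end{equation}
Here $c$ is any constant in case (I), and $c=0$ in case (B).
\medskip

\textbf{Step 2. Truncation of the nonlinearities.}\\
For $L\in\mathbb N$ let $M_{i,L}$ be the truncation level of $f_i$, and let $S_{i,L}=D_i\cap B_{1/2}\cap\{u_i>M_{i,L}\}$. On this set $f_i'(u_i)>L$. Let $\eta$ be a cut-off between $B_{1/2}$ and $B_{3/4}$.

In case (I), stability with $\varphi=\eta$ gives $\m(S_{i,L})\le C/L$. In case (B), stability with $\varphi=\eta\min\{1,L^{1/2}\operatorname{dist}(\cdot,\R^N\setminus D_i)\}$ gives $\m(S_{i,L})\le CL^{-1/2}$. For $L$ large it follows that $M_{i,L}\ge-C$ in case (I), and that $M_{i,L}\ge0$ in case (B).

Let $\chi$ be a cut-off between $B_{1/4}$ and $B_{1/2}$. Then $\zeta_{i,L}=\chi(u_i-M_{i,L})_+$ belongs to $W^{1,2}_0(D_i\cap B_{1/2})$. By \eqref{eq:apriori} and H\"older's inequality,
\[
\|\nabla\zeta_{i,L}\|_{L^2}^2\le C\int_{S_{i,L}}\big(|\nabla u_i|^2+u_i^2+1\big)\le\varepsilon_L^2,
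\]
where $\varepsilon_L$ is independent of $i$ and tends to $0$ as $L\to\infty$.

Let $w_{i,L}$ be given by Lemma \ref{lem:trunc} with $U=D_i\cap B_{1/4}$ and $U'=D_i\cap B_{1/2}$. These functions are bounded in $W^{1,2}$. By a diagonal argument, for each $L$ they converge as $i\to\infty$ to some $w_L\ge0$. The limit vanishes outside $D\cap B_{1/4}$ and satisfies $\|w_L\|_{W^{1,2}}\le C$. By (R4),
\begin{equation}\label{eq:almostsuper}
\int\nabla w_L\cdot\nabla\varphi\ge-\varepsilon_L\|\nabla\varphi\|_{L^2}\qquad\text{for all }0\le\varphi\in\Lip_c(D\cap B_{1/2}).
\end{equation}
In case (B) no approximation of $\varphi$ is needed, since its support lies in $D_i$ for large $i$.
\medskip

\textbf{Step 3. Limits of the truncated solutions.}\\
Fix $L$ and write $v_i=u_i-w_{i,L}$ and $g_i=(f_i)_L$. The functions $g_i$ are $L$-Lipschitz. The values $g_i(0)$ are bounded: test the equation with a cut-off supported in an interior ball, and use $g_i(0)\le g_i(v_i)+L|v_i|$. So $g_i$ converges locally uniformly to a Lipschitz function $g\in\F$. By (R4), the limit $v_L:=u-w_L$ solves $-\Delta v_L=g(v_L)$ in $D\cap B_{1/4}$.

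For $h>0$, convexity and stability give
\[
\int\frac{g_i(v_i)-g_i(v_i-h)}h\,\varphi_i^2\le\int|\nabla\varphi_i|^2,
\]
with $\varphi_i\to\varphi$ as in (R4). Letting $i\to\infty$ and then $h\downarrow0$ shows that $v_L$ is stable. In case (B), $v_L$ is non-negative and vanishes outside the Lipschitz set $D$, hence it vanishes on $\partial D$. Theorem \ref{thm:mono}, rescaled to $B_{1/4}$, now gives
\begin{equation}\label{eq:vL}
\Phi_{v_L}(O,2\tau)\le C\tau^{\beta'},
\end{equation}
with $C$ independent of $L$.
\medskip

\textbf{Step 4. Conclusion.}\\
By \eqref{eq:almostsuper}, any weak limit of $w_L$ as $L\to\infty$ is non-negative and superharmonic in $D\cap B_{1/2}$. It vanishes outside $B_{1/4}$, and every component of $D\cap B_{1/2}$ leaves $\overline{B}_{1/4}$. So it is zero. Hence $v_L\to u$ weakly in $W^{1,2}(B_{1/4})$, and \eqref{eq:vL} holds for $u$.

Take $c=\fint_{B_{2\tau}}u$ in case (I) and $c=0$ in case (B). By \eqref{eq:apriori}, the $L^2$ convergence and the Poincar\'e inequality,
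\[
\tau^\beta\le\limsup_{i\to\infty}\Phi_{u_i}(x_i,\tau)\le C\fint_{B_{2\tau}}|u-c|^2\le C\,\Phi_u(O,2\tau)\le C\tau^{\beta'}.
\]
This is false if $\tau$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RCD}]
Let $x\in B_{3/2}(p)$, so that $\HN(B_1(x))\ge c(N)v$. Let $\beta<\beta_0$ and take $\tau,\delta$ from Proposition \ref{prop:main} (I). Let $R\le1/4$. Since $\theta(x,\cdot)$ is monotone and takes values in $[0,1]$, at most $C(\tau,\delta)$ of the scales $\tau^jR$ fail to be $\delta$-pinched. At those scales we use the trivial bound $\Phi_u(x,\tau\rho)\le C\tau^{2-N}\Phi_u(x,\rho)$, and at the others we use \eqref{eq:step}. Therefore
\begin{equation}\label{eq:interior}
\Phi_u(x,\rho)\le C(N,v,\beta)\,(\rho/R)^\beta\,\Phi_u(x,R)\qquad\text{for }0<\rho\le R.
\end{equation}
Choose $R=R(N,v)$ so small that $\HN(B_{2R}(x))<v$, and hence $B_{2R}(x)\ne X$. By Lemma \ref{lem:higher}, $\Phi_u(x,R)\le C\|u\|_{L^1(B_2(p))}^2$.

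For $N\ge10$ this proves the stated estimate, with $a=N-2+\beta$; the radii $\rho>R$ are handled by covering. For $N\le9$ take $\beta=\beta_0/2$. The Poincar\'e inequality and the usual telescoping argument give the H\"older estimate with $\alpha=\beta/2$. The same argument on smaller balls shows that $u$ is locally bounded in $B_2(p)$. So $f(u)$ is locally bounded, and $u$ is locally Lipschitz by (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
Choose $0<2\alpha<\beta$, with $\beta$ smaller than the exponents $\beta_0$ of both kinds of model cone. Take $\tau=2^{-m}$ and $\delta$ from Proposition \ref{prop:main} (B). Uniformly in $x\in\partial\Omega$, all but $o(k)$ of the scales $\tau,\dots,\tau^k$ are $\delta$-conical and at most $\delta$. Hence
\[
\Phi_u(x,\tau^{k+1})\le\tau^{(k-o(k))\beta}\,\tau^{(2-N)o(k)}\,\Phi_u(x,\tau).
\]
It follows that
\begin{equation}\label{eq:morrey}
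\Phi_u(x,\rho)\le C\rho^{2\alpha}\|\nabla u\|^2_{L^2(\Omega)}\qquad\text{for all }x\in\partial\Omega\text{ and }\rho>0.
\end{equation}
Let $y\in\Omega$ be at distance $d$ from $\partial\Omega$, with nearest boundary point $x$. If $\rho\ge d/4$, then $B_\rho(y)\subset B_{5\rho}(x)$. If $\rho<d/4$, we first use \eqref{eq:interior}, which is scale invariant in $\R^N$, with $R=d/4$. In both cases \eqref{eq:morrey} holds at $y$. By Morrey's lemma, $\|u\|_{C^\alpha(\overline\Omega)}\le C\|\nabla u\|_{L^2}$.

Lemmas \ref{lem:higher} and \ref{lem:cacc} and a covering give $\|\nabla u\|_{L^2}\le C\|u\|_{L^2}$. Since $\|u\|_{L^2}\le\varepsilon\|u\|_{L^\infty}+C_\varepsilon\|u\|_{L^1}$, the theorem follows by absorption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brezis}]
We recall two classical arguments, which work in both settings. The minimal solutions $u_\lambda$ are constructed by monotone iteration from $0$. For $\lambda<\mu<\lambda^*$, the function $w=u_\mu-u_\lambda$ is positive and satisfies $-\Delta w\ge\lambda f'(u_\lambda)w$. Testing with $\varphi^2/w$ shows that $u_\lambda$ is stable.

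Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $\Omega$, with eigenvalue $\lambda_1$. Then $\lambda\int f(u_\lambda)\varphi_1=\lambda_1\int u_\lambda\varphi_1$. Since $f$ is superlinear, $\int u_\lambda\varphi_1$ stays bounded as $\lambda\uparrow\lambda^*$. So $u_\lambda$ is bounded in $L^1_\loc(\Omega)$.

In case ii), Theorem \ref{thm:RCD} applied on small balls gives locally uniform H\"older and energy bounds. Hence $u^*$ is a locally bounded solution, and it is locally Lipschitz by (R2).

In case i), for $\Omega'\Subset\Omega$ Theorem \ref{thm:bdry} gives
\[
\|u_\lambda\|_{C^\alpha(\overline\Omega)}\le C\,|\Omega\setminus\Omega'|\,\|u_\lambda\|_{L^\infty}+C\,\|u_\lambda\|_{L^1(\Omega')}.
\]
We choose $\Omega'$ large enough to absorb the first term on the right, and let $\lambda\uparrow\lambda^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
For $R\ge1$, the function $V=u+C(1+4R)^\gamma$ is non-negative and superharmonic in $B_{4R}(p)$. By the weak Harnack inequality, $\fint_{B_{2R}(p)}V\le CV(p)\le CR^\gamma$. Euclidean volume growth allows us to apply Theorem \ref{thm:RCD} to $(X,\sfd/R)$ with $v$ independent of $R$. Thus the $C^\alpha$ seminorm of $u$ on $B_R(p)$ is at most $CR^{\gamma-\alpha}$, which tends to $0$ as $R\to\infty$.
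\end{proof}

Two auxiliary results remain to be proved. The first is a boundary Caccioppoli inequality, valid in every Lipschitz domain.

\begin{lemma}\label{lem:cacc}
Let $3\le N\le9$ and let $\Omega\subset\R^N$ be a bounded Lipschitz domain. There are $\rho_0>0$, $s>2$ and $C$, depending only on $\Omega$, with the following property. If $u\in W^{1,2}_0(\Omega)$ is a stable solution, $x\in\partial\Omega$ and $\rho\le\rho_0$, then
\[
\Phi_u(x,\rho)\le C\fint_{B_{2\rho}(x)}u^2,\qquad\Big(\fint_{B_\rho(x)}|\nabla u|^s\Big)^{1/s}\le C\Big(\fint_{B_{2\rho}(x)}|\nabla u|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Write $d=\operatorname{dist}(\cdot,\partial\Omega)$. We have $u\ge0$. By Theorem \ref{thm:RCD} and the weak Harnack inequality, $\sup_Bu\le C(N)\inf_Bu$ for every ball $B$ with $4B\subset\Omega$.

Fix $\Lambda\ge1$ and let $y\in\Omega$ with $d(y)$ small. Moving from $y$ in the vertical direction of a Lipschitz chart, we reach a ball $B'\subset\Omega$ of radius $\Lambda d(y)$ through a Harnack chain whose length is bounded in terms of $\Lambda$ and $\Omega$. Hence $u\ge\vartheta u(y)$ on $B'$, for some $\vartheta=\vartheta(\Lambda,\Omega)\in(0,1)$. Testing stability with the first Dirichlet eigenfunction of $B'$ gives
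\begin{equation}\label{eq:fprime}
f'(\vartheta u(y))\le\frac{C(N)}{\Lambda^2d(y)^2}.
\end{equation}

\textbf{Step 2.} For $t\ge0$ let
\[
H(t):=tf'(t)-f(t)+f(0)=\int_0^t(f'(t)-f'(t'))\,dt'\ge\vartheta t\,\big(f'(t)-f'(\vartheta t)\big)\ge0.
\]
Since $f(t)\le f(0)+tf'(t)$, we obtain
\begin{equation}\label{eq:split}
f(t)\le f(0)+tf'(\vartheta t)+\vartheta^{-1}H(t).
\end{equation}
Let $\eta$ be a cut-off between $B_\rho(x)$ and $B_{2\rho}(x)$. Stability and the equation give
\begin{equation}\label{eq:test}
\int f'(u)u^2\eta^2\le\int|\nabla(u\eta)|^2=\int f(u)u\eta^2+\int u^2|\nabla\eta|^2.
\end{equation}
In particular, $\int H(u)u\eta^2\le\int u^2|\nabla\eta|^2+f(0)\int u\eta^2$. We insert \eqref{eq:split} in \eqref{eq:test} and use \eqref{eq:fprime}:
\[
\int|\nabla(u\eta)|^2\le\frac{C(N)}{\Lambda^2}\int\frac{(u\eta)^2}{d^2}+\frac2\vartheta\Big(\int u^2|\nabla\eta|^2+f(0)\int u\eta^2\Big).
\]
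Hardy's inequality $\int\xi^2/d^2\le C(\Omega)\int|\nabla\xi|^2$ holds on $W^{1,2}_0(\Omega)$ \cite{Necas}. So the first term on the right is absorbed once $\Lambda$ is fixed large.

The set $\Omega\cap B_{2\rho}(x)$ contains a ball of radius comparable to $\rho$, on which $-\Delta u\ge f(0)$. Comparison with a paraboloid gives $f(0)\rho^2\le C\fint_{B_{2\rho}(x)}u$. The first inequality of the lemma follows.
\smallskip

\textbf{Step 3.} Let $q=2N/(N+2)$. We claim that, for every $y\in\R^N$ and every small $\rho$,
\[
\fint_{B_\rho(y)}|\nabla u|^2\le C\Big(\fint_{B_{14\rho}(y)}|\nabla u|^q\Big)^{2/q}.
\]
If $B_{4\rho}(y)\subset\Omega$, this follows from Lemma \ref{lem:higher} and the Poincar\'e inequality. If $B_{4\rho}(y)$ contains a point $x\in\partial\Omega$, it follows from Step 2 on $B_{5\rho}(x)$ and the Sobolev--Poincar\'e inequality, because $u$ vanishes on a definite fraction of $B_{10\rho}(x)$. Otherwise the left-hand side is zero. Gehring's lemma \cite[Section 6.4]{Giusti} now gives the second inequality.
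\end{proof}

The second result provides the examples mentioned in the introduction.

\begin{lemma}\label{lem:examples}
Let $\Omega$ be a bounded Lipschitz domain. Suppose that near each boundary point it is the image under a $C^1$ diffeomorphism of an open set $P$ that is convex, or has convex complement, or has boundary contained in finitely many hyperplanes. Then $\Omega$ is asymptotically conical.
\end{lemma}

\begin{proof}
We show that the number of dyadic scales that are not $\delta$-conical is bounded independently of the point. Consider first $P$ itself. Let $x\in\partial P$ and $P_\rho=\rho^{-1}(P-x)$, and let $\sigma>0$ be small.

Suppose that $\partial P$ lies in $\ell$ hyperplanes. Except for at most $\ell(1+\log_2(1/\sigma))$ dyadic scales $\rho$, each hyperplane is at distance less than $\sigma\rho$ or more than $\rho$ from $x$. Translate those of the first type so that they pass through $x$. This turns $P_\rho\cap B_1$ into a cone and changes it by a set of measure at most $C\ell\sigma$.

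Suppose that $P$ is convex. The sections $P_\rho\cap\partial B_1$ increase as $\rho$ decreases, so their area $a(\rho)$ is monotone and bounded. In $B_1$, the set $P_\rho$ differs from the cone over its section by a set of measure at most $C\sigma^N+a(\sigma\rho)-a(\rho)$. For $\sigma$ small, this exceeds $\delta$ only at a bounded number of dyadic scales. The case of a convex complement is symmetric.

Finally, at small scales a $C^1$ diffeomorphism is uniformly close to its differential, which maps cones to cones and has bounded distortion. In all three cases the $\varepsilon$-neighbourhood of $\partial P_\rho$ has measure $O(\varepsilon)$ in $B_1$, uniformly in $x$ and $\rho$. So a small scale is $\delta$-conical for $\Omega$ whenever a fixed dyadic multiple of it is $c\delta$-conical for $P$, with $c>0$ depending on the chart. Finitely many charts cover $\partial\Omega$, which concludes the proof.
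\end{proof}

\end{document}
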